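\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\numberwithin{equation}{section}

\title{Monge-Amp\`ere equations with a singular density and uniqueness of the center-outward median}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a monotonicity formula for the Monge-Amp\`ere equation which requires neither continuity nor a doubling property of the densities. We use it to show, in every dimension and for all $-n<\alpha<0$, that strictly convex solutions of $\det D^2u=|x|^{\alpha}$ are asymptotically radial at the origin. We also show that the center-outward median is a single point in every dimension. In the plane, these are theorems of Daskalopoulos-Savin and of Figalli.
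\end{abstract}

\section{Introduction}
Strictly convex solutions of the Monge-Amp\`ere equation are well understood when the right-hand side lies between two positive constants, thanks to the work of Caffarelli \cite{Caf1, Caf2}. Much less is known when it blows up at a point. The model problem is
\begin{equation}\label{eq: main}
\det D^2u=g(x)|x|^{\alpha}\quad\text{near }0\in\R^n,\qquad -n<\alpha<0,
\end{equation}
where $n\geq2$, the function $g$ is positive, and $u$ is a convex Alexandrov solution. For $n=2$ and $g=1$, Daskalopoulos and Savin \cite{DS} proved that every solution behaves at the origin like the radial one. Their methods are two-dimensional, and to our knowledge the problem has remained open for $n\geq3$. One difficulty is that for $\alpha\leq-1$ the measure $|x|^\alpha dx$ is not doubling on ellipsoids, so that Caffarelli's theory does not even give the differentiability of $u$ at the origin.

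The case $\alpha=1-n$ is of particular interest in statistics. Let $B$ be the open unit ball, $\omega_n=|B|$, and let $\mathcal U=(n\omega_n)^{-1}|x|^{1-n}1_B\,dx$. Given a probability measure $P=f\,dy$ on $\R^n$, McCann's theorem \cite{McC} provides a convex function $\psi$ on $B$ such that $Q=\nabla\psi$ pushes $\mathcal U$ forward to $P$. The map $Q$ is the {\em center-outward quantile function} of $P$ \cite{CGHH, HBCM}, and the compact convex set $\partial\psi(0)$ is its {\em center-outward median}. Figalli \cite{Fig} proved that
\begin{equation}\label{eq: figalli}
f,\ 1/f\in L^\infty_{loc}(\R^n)\quad\Longrightarrow\quad Q:B\setminus\{0\}\to\R^n\setminus\partial\psi(0)\text{ is a homeomorphism.}
\end{equation}
He also proved that the median has measure zero, and that it is a single point when $n=2$. More general supports were studied in \cite{BGH, BG}. As far as we know, it has remained open whether the median in \eqref{eq: figalli} is a single point when $n\geq3$.

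In this paper, we settle both questions. Our starting point is the idea of Tong and Yau \cite{TY} of weighting the Monge-Amp\`ere measure by a function of $u^\star=\langle x,\nabla u\rangle-u$. They showed that such weights are compatible with integration by parts, and that for $u$ vanishing on $\partial\Omega$ the integral $\int_\Omega(-u)(u^\star)^{-n-1}\det D^2u$ depends only on $\Omega$. We combine an identity of this kind with its Legendre dual, and find that for solutions of $\det D^2u=|x|^\alpha$ with $u\geq u(0)=0$, the quantity
\[r^{-1-\frac{an}{a+n}}\int\Big(n(r-au)_++a(r-nu^\star)_+\Big)\det D^2u,\qquad a=n+\alpha,\]
is non-increasing in $r$.

The closest earlier result is the monotonicity formula of Collins and Tong \cite{CT} for the measure of $\{\langle x,\nabla u\rangle\leq r\}$. It has the same scaling, and we follow them in using monotonicity to obtain homogeneous blow-ups. Their formula comes from the linearized operator and is proved for continuous doubling densities. Ours uses only first derivatives of $u$. It holds without doubling, and for merely measurable densities it holds with a different exponent. Our main results are the following.

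\begin{theorem}\label{thm: radial}
Let $n\geq2$ and $-n<\alpha<0$, and let $g$ be measurable with $\lim_{x\to0}g(x)=g_0\in(0,\infty)$. Let $u$ solve \eqref{eq: main}, and suppose that some supporting affine function $\ell$ of $u$ at the origin agrees with $u$ only at the origin. Then, as $x\to0$,
\[u(x)-\ell(x)=\frac{n}{2n+\alpha}\left(\frac{ng_0}{n+\alpha}\right)^{\frac1n}|x|^{2+\frac\alpha n}\,(1+o(1)).\]
\end{theorem}

The hypothesis on $\ell$ excludes singularities of Pogorelov type, and is automatic when $n=2$. No modulus of continuity is required of $g$. The conclusion fails for $\alpha=0$, by affine invariance.

\begin{theorem}\label{thm: median}
Let $n\geq 2$ and let $P=f\,dy$ be a probability measure concentrated on an open convex set $Y\subset\R^n$. Assume that $f$ and $1/f$ are bounded on bounded subsets of $Y$. Then
\begin{enumerate}
\item The median $\partial\psi(0)$ is a single point $y_0$. If $\lambda\leq f\leq\Lambda$ in $Y$ near $y_0$ and $0<\theta<\frac{\lambda}{n\Lambda}$, then $|y-y_0|\leq C|x|^\theta$ for all small $x$ and all $y\in\partial\psi(x)$.
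\item If $Y=\R^n$, then $Q$ is a homeomorphism from $B$ onto $\R^n$.
\item If $Y=\R^n$ and $f$ is continuous at $y_0$, then as $x\to0$,
\[Q(x)=y_0+\left(\frac{|x|}{\omega_nf(y_0)}\right)^{\frac1n}\left(\frac{x}{|x|}+o(1)\right).\]
\end{enumerate}
\end{theorem}

The last part says that the innermost quantile contours are asymptotically round spheres, however anisotropic $P$ may be.

The plan of the paper is the following. In Section~\ref{section: functional}, we define our functional and prove the monotonicity formula. In Section~\ref{section: median}, we deduce the first two parts of Theorem~\ref{thm: median}. In Section~\ref{section: singular}, we classify blow-up limits and prove Theorem~\ref{thm: radial} and the rest of Theorem~\ref{thm: median}. Finally, in Section~\ref{section: minkowski}, we use the same classification to prove uniqueness in the $L_p$ Minkowski problem with nearly constant data for all $-n<p<0$.

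\section{A generalized Monge-Amp\`ere functional}\label{section: functional}
In this section, $u,v:\R^n\to[0,\infty]$ are convex functions which are Legendre transforms of each other, with $u(0)=v(0)=0$. We fix a finite measure $\pi$ on the set
\[\{(x,y): y\in\partial u(x)\}=\{(x,y): u(x)+v(y)=\langle x,y\rangle\}\]
whose marginals $\mu$ and $\nu$ are absolutely continuous. Then $\pi$-almost everywhere, we have $v(y)=u^\star(x)$ and
\[u+v=\langle x,\nabla u(x)\rangle=\langle y,\nabla v(y)\rangle.\]

\subsection{Integral identities}
If $u$ is smooth and strictly convex, then for any function $G$, the pull-back of $\operatorname{div}(G(v)y)\,dy$ under $\nabla u$ is
\[\Big(nG(u^\star)+G'(u^\star)(u+u^\star)\Big)\det D^2u\,dx.\]
The choice $G(s)=s^{-n}/n$ gives the integrand of Tong and Yau. We will take $G(s)=(t-s)_+$ instead, and we need the result in the following weak form.

\begin{lem}\label{lem: identity}
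Let $w:\R^n\to[0,\infty]$ be convex with $w(0)=0$. Let $a>0$ and $d\sigma=\rho(x)|x|^{a-n}dx$, where $\rho\geq0$ is non-increasing along rays from the origin. Then for every $t>0$,
\[\int_{\{w<t\}}\langle x,\nabla w\rangle\,d\sigma\leq a\int(t-w)_+\,d\sigma.\]
\end{lem}
\begin{proof}
In polar coordinates, it suffices to consider one ray. There $w$ is non-decreasing, and $\rho$ is a superposition of indicator functions of intervals $(0,R)$, so we may take $\rho=1_{(0,R)}$. After decreasing $R$, we may also assume $w<t$ on $(0,R)$. By Fubini's theorem,
\[\int_0^Rw'(r)r^a\,dr=a\int_0^R\big(w(R^-)-w(r)\big)r^{a-1}dr\leq a\int_0^R(t-w(r))r^{a-1}dr.\qedhere\]
\end{proof}

\subsection{A monotonicity formula}
Given $a,b>0$, we set $\gamma=\frac{ab}{a+b}$ and define
\begin{equation}\label{def: W}
\W(r):=\int\Big(b(r-au)_++a(r-bv)_+\Big)\,d\pi.
\end{equation}
We also write $I_r=\{au<r\}$, $J_r=\{bv<r\}$ and
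\[\D(r):=\int_{I_r\triangle J_r}|au-bv|\,d\pi.\]
In our applications, Lemma~\ref{lem: identity} applied to $u$ and to $v$ will give
\begin{equation}\label{eq: hypothesis}
\int_{I_r}(u+v)\,d\pi\leq(1+\eps)\int(r-au)_+\,d\pi,\qquad\int_{J_r}(u+v)\,d\pi\leq(1+\eps)\int(r-bv)_+\,d\pi,
\end{equation}
for some $\eps\in[0,1]$. The function $\W$ is convex, and $\W'$ will denote its left derivative.

\begin{theorem}[Monotonicity]\label{thm: monotonicity}
If \eqref{eq: hypothesis} holds at $r$, then
\begin{equation}\label{eq: monotonicity}
r\W'(r)-(1+\gamma)\W(r)\leq\gamma\eps\W(r)-\gamma\D(r).
\end{equation}
In particular, $r^{-1-\gamma}\W(r)$ is non-increasing on any interval where \eqref{eq: hypothesis} holds with $\eps=0$.
\end{theorem}
\begin{proof}
We have $\W'(r)=b\pi(I_r)+a\pi(J_r)$, and therefore
\[r\W'-\W=\int_{I_r}abu\,d\pi+\int_{J_r}abv\,d\pi.\]
By the definition of $\gamma$,
\[abu=\gamma b(u+v)+\gamma(au-bv),\qquad abv=\gamma a(u+v)-\gamma(au-bv).\]
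Hence \eqref{eq: hypothesis} gives
\[r\W'-\W\leq\gamma(1+\eps)\W+\gamma\int(1_{I_r}-1_{J_r})(au-bv)\,d\pi.\]
Since $au<bv$ on $I_r\setminus J_r$ and $au>bv$ on $J_r\setminus I_r$, the last integral equals $-\D(r)$.
\end{proof}

The next lemma relates $\W$ to the shape of the sublevel sets of $v$. We denote by $E^\circ$ the polar body of $E$.

\begin{lem}\label{lem: sections}
\begin{enumerate}
\item If $b\geq1$ and \eqref{eq: hypothesis} holds at $r$, then
\[\tfrac{a}{2}\,r\,\nu\big(\{v<\tfrac r{2b}\}\big)\leq\W(r)\leq(a+2b)\,r\,\nu(\{v<4r\}).\]
\item If $E$ is an ellipsoid centered at the origin and $v\leq s$ on $z+E$, then $\nu(z+\frac12E)\leq\mu(2sE^\circ)$.
\end{enumerate}
\end{lem}
\begin{proof}
The lower bound in the first part is clear from \eqref{def: W}. By \eqref{eq: hypothesis}, we have $\int_{I_r}v\,d\pi\leq2r\pi(I_r)$, so Chebyshev's inequality gives $\pi(I_r)\leq2\nu(\{v<4r\})$. Since $\W(r)\leq r(b\pi(I_r)+a\pi(J_r))$, the upper bound follows.

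For the second part, let $y\in z+\frac12E$ and $x\in\partial v(y)$. For every $e\in E$ we have $\frac12\langle x,e\rangle\leq v(y+\frac e2)-v(y)\leq s$, which means that $x\in2sE^\circ$.
\end{proof}

\section{The center-outward median}\label{section: median}
The measure $\mathcal U$ corresponds to $a=1$, and then $\gamma<1$ no matter how large $b$ is. This allows us to absorb the oscillation of $f$ into $b$.

\begin{proof}[Proof of Theorem~\ref{thm: median}, parts 1 and 2]
Since $\nabla\psi\in Y$ almost everywhere and $Y$ is convex, we have $\partial\psi(B)\subset\overline Y$. Pick any $y_0\in\partial\psi(0)$. After translating $P$ and adding an affine function to $\psi$, we may assume $y_0=0$ and $\psi\geq\psi(0)=0$. Let $u$ be the lower semicontinuous convex extension of $\psi$ which is $+\infty$ outside $\overline B$. Let $v$ be its Legendre transform, and let $\pi$ be the image of $\mathcal U$ under $x\mapsto(x,\nabla\psi(x))$. Then $\mu=\mathcal U$ and $\nu=P$. The function $v$ is finite, and it is coercive because $u$ is bounded near the origin. Thus the sets
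\[T_s:=\{v<s\}\cap Y,\qquad s>0,\]
are bounded, open and convex, and contain $0$ in their closure.

Fix $s_0>0$, and let $0<\lambda\leq f\leq\Lambda$ on $T_{s_0}$. We take
\[a=1,\qquad b=\frac{n\Lambda}{\lambda},\qquad\gamma=\frac b{1+b}.\]
Lemma~\ref{lem: identity}, with $w=u$ and $\rho=1_B$, gives the first inequality in \eqref{eq: hypothesis} with $\eps=0$. Since $0\in\overline Y$, the lemma also applies with $w=v$, $\rho=1_Y$ and exponent $n$. For $s\leq s_0$ it gives
\[\int_{\{v<s\}}(u+v)\,d\pi\leq\Lambda\int_{T_s}\langle y,\nabla v\rangle\,dy\leq n\Lambda\int_Y(s-v)_+\,dy\leq b\int(s-v)_+\,d\pi.\]
So \eqref{eq: hypothesis} holds with $\eps=0$ for all $r\leq s_0$. By Theorem~\ref{thm: monotonicity}, $\W(r)\geq cr^{1+\gamma}$ for these $r$, and the first part of Lemma~\ref{lem: sections} yields
\begin{equation}\label{eq: lower-volume}
|T_s|\geq cs^\gamma\qquad\text{for }0<s\leq s_0.
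\end{equation}
Here and below, $c$ and $C$ are positive constants independent of $s$.

By John's lemma, there is a centered ellipsoid $E$ with $z+E\subset T_s\subset z+nE$. Let $d$ be its longest semi-axis, so that $2sE^\circ$ lies in a slab $\{|\langle x,e\rangle|\leq2s/d\}$ with $|e|=1$. Fix $\kappa\in(\gamma,1)$. In polar coordinates we see that $\int|\langle x,e\rangle|^{-\kappa}d\mathcal U<\infty$. By \eqref{eq: lower-volume} and the second part of Lemma~\ref{lem: sections},
\[cs^\gamma\leq P\big(z+\tfrac12E\big)\leq\mathcal U(2sE^\circ)\leq C\Big(\frac sd\Big)^\kappa.\]
Therefore $\operatorname{diam}T_s\leq Cs^\eta$, where $\eta=1-\gamma/\kappa$ can be any number in $(0,\frac1{1+b})$. It follows that
\begin{equation}\label{eq: diameter}
y\in\overline Y,\quad v(y)<s\leq s_0\qquad\Longrightarrow\qquad|y|\leq Cs^\eta.
\end{equation}

Since $v$ vanishes on $\partial\psi(0)\subset\overline Y$, this proves $\partial\psi(0)=\{0\}$. Now let $x\neq0$ be small and $0\neq y\in\partial\psi(x)$. Then $|y|$ is bounded and $v(y)\leq|x||y|$. Taking $s=2|x||y|$ in \eqref{eq: diameter}, we get $|y|\leq C|x|^{\eta/(1-\eta)}$, and $\eta/(1-\eta)$ can be any number in $(0,1/b)$. Finally, $T_{s_0}$ shrinks to the origin as $s_0\to0$, so the bounds $\lambda,\Lambda$ are only needed near the median. This proves part 1.

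If $Y=\R^n$, then part 1 and \eqref{eq: figalli} show that $Q:B\to\R^n$ is a continuous bijection. It is a homeomorphism by invariance of domain.
\end{proof}

\begin{remark}
Some assumption on the shape of $Y$ is necessary. If $P$ is uniform on a spherical shell, then its median is the entire inner ball.
\end{remark}

\section{Behavior at the singular point}\label{section: singular}
From now on we assume $-n<\alpha<0$, and we set
\[a=n+\alpha,\qquad b=n,\qquad\beta=1+\frac an,\qquad q=1+\frac na.\]
Thus $\beta$ and $q$ are conjugate exponents, $n\beta=2n+\alpha$, and $\gamma=n/q$. The radial solution of $\det D^2u=|x|^\alpha$ is $u_0=\frac1\beta(\frac na)^{1/n}|x|^\beta$, and we denote its Legendre transform by $v_0$.

\subsection{Homogeneous solutions}
A finite convex function $u\geq0$ which is positively homogeneous of degree $\beta$ has the form $u=h^\beta/\beta$, where $h$ is the support function of a compact convex set $K\ni0$. If $K$ has interior points, $S_K$ is its surface area measure and $\omega\subset S^{n-1}$ is a Borel set, then
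\begin{equation}\label{eq: sector}
\big|\partial u\big(\{x: x/|x|\in\omega,\ 0<h(x)\leq1\}\big)\big|=\frac1n\int_\omega h\,dS_K.
\end{equation}
Indeed, both sides are the volume of the cone over the points of $\partial K$ with an outer normal in $\omega$.

We will use the following theorem of Brendle, Choi and Daskalopoulos \cite{BCD}. For $n=2$, see Andrews \cite{And}.

\begin{theorem}\label{thm: BCD}
Let $K\subset\R^n$ be a smooth convex body with positive Gauss curvature $\mathcal K$ and support function $h$. If $\mathcal K^\tau=ch$ for some $\tau>\frac1{n+1}$ and $c>0$, then $K$ is a ball centered at the origin.
\end{theorem}

We do not know in advance that the sections of a solution are round. We must therefore allow arbitrary linear changes of variables, under which the density may degenerate.

\begin{prop}\label{prop: classification}
Let $u:\R^n\to[0,\infty)$ be convex and positively homogeneous of degree $\beta$. Suppose that its Monge-Amp\`ere measure $\sigma$ is non-zero and is the weak limit of $c_j|A_jx|^\alpha dx$, where $c_j>0$ and $A_j\in GL(n)$. Then a subsequence of $A_j/\|A_j\|$ converges to an invertible matrix $A$, and $u$ is a multiple of $|Ax|^\beta$.
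\end{prop}
\begin{proof}
We pass to subsequences freely. Write $|A_jx|=|D_jO_jx|$ with $D_j$ diagonal and $O_j$ orthogonal and convergent. After rotating, we may assume that $A_j$ itself is diagonal, with positive entries in decreasing order. Divide it by its entry of index $\lfloor|\alpha|\rfloor+1$. We then obtain a splitting
\[x=(x',x'',x''')\in\R^k\times\R^l\times\R^m,\qquad k\leq|\alpha|<k+l,\]
such that the entries of the first block $A_j'$ tend to infinity, those of the second block have positive limits, and those of the third block tend to zero. After a fixed linear change of $x''$, the second block tends to the identity. Our goal is to show $k=m=0$. Let $V=\{x'=0\}$.

\begin{claim}\label{claim: limit}
The measure $\sigma$ is supported on $V$, and equals $c|x''|^{\alpha+k}dx''dx'''$ for some $c>0$.
\end{claim}
\begin{proof}
It suffices to show that some positive multiples of $|A_jx|^\alpha dx$ converge to a measure of this form. Write $z=(x'',x''')$ and $\rho_j(z)=|A_j(0,z)|$. Then $\rho_j\to|x''|$, and $\rho_j\geq|x''|/2$ for large $j$. For $\zeta\in C_c^1(\R^n)$, a change of variables gives
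\[\det A_j'\int\zeta\,|A_jx|^\alpha dx=\int\rho_j^{\alpha+k}\left(\int_{\R^k}\zeta\big(\rho_j(A_j')^{-1}w,z\big)(1+|w|^2)^{\frac\alpha2}dw\right)dz,\]
where the inner integration is omitted if $k=0$. If $k<|\alpha|$, we conclude by dominated convergence, since $\alpha+k>-l$.

If $k=|\alpha|$, let $\Gamma_j$ be the integral of $(1+|w|^2)^{-k/2}$ over $\{|(A_j')^{-1}w|\leq1\}$, so that $\Gamma_j\to\infty$. Using $(1+|w|^2)^{-k/2}\leq|w|^{-k}$ and polar coordinates, we see that the inner integral differs from $\Gamma_j\zeta(0,z)$ by at most
\[C\sup_{|e|=1}\int_0^\infty\big|\zeta(\rho_jte,z)-\zeta(0,z)1_{\{t\leq1\}}\big|\frac{dt}t\leq C(1+|\log\rho_j|).\]
This is locally integrable in $z$, uniformly in $j$. We conclude by dividing by $\Gamma_j$.
\end{proof}

Let $v$ be the Legendre transform of $u$, and let $\C$ be the interior of $\{v<\infty\}$. Then $\sigma$ is the image of Lebesgue measure on $\C$ under $\nabla v$. In particular, the open convex cone $\C$ is non-empty. Its polar cone is $N:=\{u=0\}$, so $N$ contains no line, and
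\[\overline\C=\{e:\langle e,\xi\rangle\leq0\text{ for all }\xi\in N\}.\]
The sublevel sets of $v$ are bounded, and Euler's identity gives $au(\nabla v(y))=nv(y)$ for almost every $y\in\C$. Hence for $e\in\overline\C$ we have
\begin{equation}\label{eq: balance}
\int_{\{u<n\}}\langle e,x\rangle\,d\sigma=\int_{\C\cap\{v<a\}}\partial_ev\,dy\geq0.
\end{equation}
To see the inequality, note that $\C+e\subset\C$. A line in the direction $e$ therefore meets $\C\cap\{v<a\}$, if at all, in an interval at whose forward endpoint $v=a$. The variation of $v$ on this interval is at most $2a$, so the integrals converge absolutely.

We will use the following separation property twice. If $N\neq\{0\}$ and a subspace $H$ meets $N$ only at the origin, then
\begin{equation}\label{eq: separation}
\text{there is }e\in H^\perp\text{ such that }\langle e,\xi\rangle<0\text{ for all }\xi\in N\setminus\{0\}.
\end{equation}
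This holds because the convex hull of $N\cap S^{n-1}$ is a compact subset of $N\setminus\{0\}$, and so is disjoint from $H$.

\begin{claim}\label{claim: interior}
$N\cap V=\{0\}$.
\end{claim}
\begin{proof}
We adapt the reflection argument by which Guan-Ni \cite{GN} and Andrews-Guan-Ni \cite{AGN} show that the entropy point of a convex body is an interior point. Suppose the claim fails. We first find $\xi\in N\cap V$ and $e\in\overline\C$ with $\langle e,\xi\rangle<0$, such that the linear involution
\[\mathcal R:V\to V,\qquad\mathcal Rx=x-2\frac{\langle e,x\rangle}{\langle e,\xi\rangle}\,\xi,\]
preserves $|x''|$.

If some non-zero $\xi\in N\cap V$ has $\xi''=0$, we take this $\xi$ and any $e\in\C$. Otherwise, the projection $N''$ of $N\cap V$ to $\R^l$ is a non-zero closed convex cone containing no line. Let $\eta\neq0$ be the point of least norm in the convex hull of the unit vectors of $N''$. Then $\eta\in N''$ and $\langle\eta,\cdot\rangle>0$ on $N''\setminus\{0\}$. Choose $\xi\in N\cap V$ with $\xi''=\eta$, and let $e$ be given by \eqref{eq: separation} for $H=\{x\in V:\langle\eta,x''\rangle=0\}$. On $V$, the function $\langle e,x\rangle$ is a negative multiple of $\langle\eta,x''\rangle$. So $\mathcal R$ acts on $x''$ as the orthogonal reflection in $\eta^\perp$, as required.

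By Claim~\ref{claim: limit}, $\mathcal R$ preserves $\sigma$. It also changes the sign of $\langle e,x\rangle$. Let
\[S_\pm=\{x\in V: u(x)<n,\ \pm\langle e,x\rangle>0\}.\]
Since $\xi\in N$, we have $u(x+t\xi)\leq u(x)$ for $t\geq0$, and therefore $\mathcal R(S_+)\subset S_-$. By \eqref{eq: balance},
\[0\leq\int_{S_+\cup S_-}\langle e,x\rangle\,d\sigma=\int_{S_-\setminus\mathcal R(S_+)}\langle e,x\rangle\,d\sigma.\]
The last integrand is negative, so the relatively open convex sets $\mathcal R(S_+)$ and $S_-$ differ by a null set in $V$, and hence coincide. For all $t>0$ we have $t\xi\in S_-$, and so $-t\xi=\mathcal R(t\xi)\in S_+$. This forces $u(-\xi)=0$, which is impossible since $N$ contains no line.
\end{proof}

Suppose now that $k\geq1$. Then there is a non-zero $e\in V^\perp\cap\overline\C$. This is trivial if $N=\{0\}$, and otherwise follows from Claim~\ref{claim: interior} and \eqref{eq: separation}. Since $\sigma$ is supported on $V$, we have $\partial_ev=0$ almost everywhere in $\C$. So $v$ is constant on the rays $y+\R_+e$ with $y\in\C$, contradicting the boundedness of its sublevel sets. We conclude that $k=0$, $N=\{0\}$ and $\C=\R^n$.

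Next we rule out $m\geq1$ by an identity of Pohozaev type. In that case, the density of $\sigma$ is independent of $x_n$. Integrating by parts in $x_n$ and in $y_n$, we get
\[\int(n-u)_+\,d\sigma=\int_{\{u<n\}}x_n\partial_nu\,d\sigma=\int_{\{v<a\}}y_n\partial_nv\,dy=\int(a-v)_+\,dy=\frac an\int(n-u)_+\,d\sigma.\]
This is impossible because $a<n$.

Thus $\sigma=c|x|^\alpha dx$ and $u=h^\beta/\beta$ with $h>0$ on the sphere. By \eqref{eq: sector}, $S_K$ has density $c'h^{-1-a}$, which is positive and Lipschitz. By Caffarelli's regularity theorem for the Minkowski problem \cite{Caf1, Caf2} and the Schauder estimates, $K$ is smooth with Gauss curvature $h^{1+a}/c'$. Since $\frac1{1+a}>\frac1{1+n}$, Theorem~\ref{thm: BCD} shows that $K$ is a centered ball.
\end{proof}

\subsection{Blow-up limits}
Let $u$ be as in Theorem~\ref{thm: radial}. We may assume $\ell=0$ and $g_0=1$. The sets $\{u<t\}$ shrink to the origin as $t\to0$. Fix $t_0>0$ so that $X=\{u<t_0\}$ is relatively compact in the domain of $u$ and $\frac34\leq g\leq\frac43$ almost everywhere on $X$. We redefine $u=+\infty$ outside $\overline X$, and let $v$ be its Legendre transform, which is finite and coercive. Let $\nu$ be Lebesgue measure on $Z:=\partial u(X)$, and let $\pi$ be the image of $\nu$ under $y\mapsto(\nabla v(y),y)$. Since $u$ is an Alexandrov solution, the first marginal of $\pi$ is $\mu=g|x|^\alpha1_X\,dx$. We now write $T_s=\{v<s\}$ and
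\[\chi(r):=r^{-1-\gamma}\W(r).\]

\begin{lem}\label{lem: bounds}
For small $r$, \eqref{eq: hypothesis} holds with $\eps=\eps(r)$, where $\eps(r)\to0$ as $r\to0$. Moreover,
\[C^{-1}r|T_r|\leq\W(r)\leq Cr|T_r|\qquad\text{and}\qquad\chi(r)\leq C.\]
\end{lem}
\begin{proof}
The first inequality in \eqref{eq: hypothesis} follows from Lemma~\ref{lem: identity}, with $1+\eps(r)$ the ratio of the essential supremum and infimum of $g$ on $\{au<r\}$. The second follows from the same lemma once we know that $Z$ is star-shaped. Let $y\in\partial u(x)$ with $x\in X$, let $0<t<1$, and let $x_t\in\partial v(ty)$. Monotonicity of $\partial v$ gives $\langle x-x_t,y\rangle\geq0$. Hence $u(x_t)\leq u(x)-t\langle x-x_t,y\rangle<t_0$, so $ty\in Z$.

For $r\leq t_0$ we also have $\frac12T_r\subset Z$. Indeed, if $2y\in T_r$ and $x\in\partial v(y)$, then $u(x)\leq\langle x,y\rangle\leq v(2y)<r$. By convexity, $\frac1{2n}T_r\subset T_{r/2n}$ and $T_{4r}\subset4T_r$. So the bounds for $\W$ follow from the first part of Lemma~\ref{lem: sections}.

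Finally, let $z+E$ be the John ellipsoid of $\frac12T_r$. Since $\alpha<0$, we have $\mu(F)\leq C|F|^{a/n}$ for every Borel set $F$. The second part of Lemma~\ref{lem: sections} gives
\[c|T_r|\leq\mu(2rE^\circ)\leq Cr^a|T_r|^{-a/n}.\]
This says that $|T_r|\leq Cr^\gamma$, so $\chi$ is bounded.
\end{proof}

\begin{prop}\label{prop: blow-up}
Suppose that $r_j\to0$ and $\chi(Rr_j)/\chi(r_j)\to1$ for every $R>0$. Then $u(r_j^{1/\beta}x)/r_j\to u_0(x)$ locally uniformly on $\R^n$, and
\[\chi(r_j)\to\chi_0:=(n+a)\int(1-nv_0)_+\,dy.\]
\end{prop}
\begin{proof}
It suffices to prove this along a subsequence. Choose $L_j\in GL(n)$ so that $L_j^{-1}T_{r_j}$ lies between a ball of radius $1$ and the concentric ball of radius $n$. Set
\[v_j(y)=\frac{v(L_jy)}{r_j},\qquad u_j(x)=\frac{u(A_jx)}{r_j},\qquad A_j=r_j(L_j^{T})^{-1}.\]
Then $u_j$ and $v_j$ are Legendre transforms of each other, and $\{v_j<M\}\subset\{|y|\leq2nM\}$ for $M\geq1$.

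By \cite[Theorems 7.6 and 7.17]{RW}, a subsequence of $v_j$ epi-converges to a lower semicontinuous convex function $v_\infty\geq0$. This function vanishes at the origin and has bounded sublevel sets, and the interior $\C$ of its domain is non-empty. Moreover, $v_j\to v_\infty$ locally uniformly in $\C$, and $v_j\to\infty$ outside $\overline\C$. The functions $v_j^\star=\langle y,\nabla v_j\rangle-v_j=u_j(\nabla v_j)$ converge to $v_\infty^\star$ almost everywhere in $\C$. Up to a null set, $Z_j:=L_j^{-1}Z$ equals $\{v_j^\star<t_0/r_j\}$, so almost every point of $\C$ lies in $Z_j$ for large $j$.

The rescaled functional is
\[\W_j(R):=\frac{\W(Rr_j)}{r_j|\det L_j|}=\int_{Z_j}\Big(n(R-av_j^\star)_++a(R-nv_j)_+\Big)\,dy,\]
and we define $\D_j$ from $\D$ in the same way. By Lemma~\ref{lem: bounds}, we may assume $\W_j(1)\to w\in(0,\infty)$. The hypothesis then says that $\W_j(R)\to wR^{1+\gamma}$ for all $R>0$. Dividing \eqref{eq: monotonicity} by $R^{2+\gamma}$ and integrating, we get $\int_{1/M}^M\D_j(R)\,dR\to0$ for every $M>1$. By Fatou's lemma, $av_\infty^\star=nv_\infty$ almost everywhere in $\C$. This is Euler's identity, so
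\begin{equation}\label{eq: euler}
v_\infty(ty)=t^qv_\infty(y)\qquad\text{for }y\in\C,\ 0<t\leq1.
\end{equation}

\begin{claim}\label{claim: cone}
For all $R>0$ we have $wR^{1+\gamma}=(n+a)\int_\C(R-nv_\infty)_+\,dy$, and $\C$ is a cone.
\end{claim}
\begin{proof}
Let $M>\max(1,R)$. By \eqref{eq: hypothesis}, the contribution of $\{v_j\geq M\}$ to $\W_j(R)$ is at most
\[\frac{nR}M\int_{Z_j\cap\{av_j^\star<R\}}v_j\,dy\leq\frac{2R}M\W_j(R).\]
The sets $\{v_j<M\}$ are uniformly bounded, and on them we can use dominated convergence. Letting $j\to\infty$ and then $M\to\infty$ gives the formula.

Differentiating in $R$, we see that the open convex sets $\C_s=\C\cap\{v_\infty<s\}$ have volume $cs^{n/q}$. By \eqref{eq: euler}, we have $t\C_s\subset\C_{t^qs}$ for $0<t\leq1$. The two sets have the same volume, so they are equal. Taking the union over $s$ gives $t\C=\C$.
\end{proof}

Therefore $v_\infty$ is homogeneous of degree $q$. Its Legendre transform $u_\infty$ is finite, non-negative and homogeneous of degree $\beta$, with non-zero Monge-Amp\`ere measure. The Legendre transform is continuous under epi-convergence \cite[Theorem 11.34]{RW}, so $u_j\to u_\infty$ locally uniformly on $\R^n$. In particular $u(A_jx)\to0$, and hence $A_jx\to0$, locally uniformly in $x$. With $\tilde A_j=r_j^{-1/\beta}A_j$, we have on each compact set, for large $j$,
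\[\det D^2u_j=g(A_jx)(\det\tilde A_j)^2|\tilde A_jx|^\alpha.\]
By the weak continuity of Monge-Amp\`ere measures, $(\det\tilde A_j)^2|\tilde A_jx|^\alpha dx\to\det D^2u_\infty$.

We may now apply Proposition~\ref{prop: classification}, so that $\tilde A_j/\|\tilde A_j\|$ has an invertible limit along a subsequence. The density $(\det\tilde A_j)^2|\tilde A_jx|^\alpha$ is homogeneous of degree $2n+\alpha>0$ in $\tilde A_j$, and its limit is non-zero and locally finite. So $\tilde A_j$ itself converges to an invertible matrix $A$, and $u_\infty$ is a multiple of $|Ax|^\beta$. The equation identifies this multiple as $u_\infty=u_0\circ A$. Hence
\[\frac{u(r_j^{1/\beta}x)}{r_j}=u_j(\tilde A_j^{-1}x)\to u_0(x).\]
Finally, $|\det L_j|=r_j^\gamma/|\det\tilde A_j|$, so $\chi(r_j)\to w/|\det A|$. This equals $\chi_0$ by Claim~\ref{claim: cone}, because $v_\infty=v_0\circ(A^T)^{-1}$.
\end{proof}

\subsection{Radial asymptotics}
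It remains to show that $\chi$ has a positive limit. This does not follow from \eqref{eq: monotonicity} alone, since $\eps(r)/r$ need not be integrable.

\begin{proof}[Proof of Theorem~\ref{thm: radial}]
Let $\phi(\tau)=\log\big(\chi(e^{-\tau})/\chi_0\big)$ for large $\tau$. By Lemma~\ref{lem: bounds} and Theorem~\ref{thm: monotonicity}, $\phi$ is locally Lipschitz and bounded above, and $\phi'(\tau)\geq-\gamma\eps(e^{-\tau})\to0$.

Fix $\delta>0$. We claim that there are $L\geq1$ and $\tau_0$ such that
\begin{equation}\label{eq: gain}
\tau\geq\tau_0,\quad|\phi(\tau)|\geq\delta\qquad\Longrightarrow\qquad\phi(\tau+L)\geq\phi(\tau-L)+\frac1L.
\end{equation}
Otherwise, for $L=j$ the implication fails at arbitrarily large $\tau$. Choose such a point $\tau_j\geq j$, so large that the negative variation of $\phi$ on $[\tau_j-j,\tau_j+j]$ is less than $1/j$. Then the total variation on this interval is less than $3/j$. Proposition~\ref{prop: blow-up} applies to $r_j=e^{-\tau_j}$ and gives $\phi(\tau_j)\to0$, a contradiction.

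Increase $\tau_0$ so that $\phi(\tau+L)\geq\phi(\tau)-\delta$ for $\tau\geq\tau_0$. If $\phi(\tau)\geq2\delta$ for some $\tau\geq\tau_0$, then $\phi(\tau+L)\geq\delta$, and \eqref{eq: gain} gives $\phi(\tau+2L)\geq\phi(\tau)+1/L$. Iterating this contradicts the upper bound for $\phi$.

If $\phi(\tau)\leq-2\delta$ for some $\tau\geq\tau_0+2L$, then $\phi(\tau-L)\leq-\delta$, and \eqref{eq: gain} gives $\phi(\tau-2L)\leq\phi(\tau)-1/L$. Iterating backwards, we obtain
\[\min_{[\tau_0,\tau_0+2L]}\phi\leq-\frac1L\left\lfloor\frac{\tau-\tau_0}{2L}\right\rfloor,\]
which bounds $\t$ from above, where $\t:=\tau$ is the point we started from.

Hence $|\phi|<2\delta$ eventually, and we have shown that $\chi(r)\to\chi_0$. Proposition~\ref{prop: blow-up} now applies to every sequence $r_j\to0$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: median}, part 3]
By part 2, $Q$ is a homeomorphism, so $\psi$ is $C^1$ and strictly convex. For every Borel set $F\subset B$ we have $|Q(F)|=\int_Ff(Q)^{-1}d\mathcal U$. Thus $\psi$ solves \eqref{eq: main} with $\alpha=1-n$ and $g=(n\omega_nf(Q))^{-1}$, and $g$ is continuous at the origin. By Theorem~\ref{thm: radial}, as $t\to0$,
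\[t^{-1-\frac1n}\big(\psi(tx)-\psi(0)-t\langle y_0,x\rangle\big)\to\frac n{n+1}\big(\omega_nf(y_0)\big)^{-\frac1n}|x|^{1+\frac1n}\]
locally uniformly. These functions are convex and the limit is $C^1$, so the gradients converge uniformly on the unit sphere. This is the stated formula for $Q$.
\end{proof}

\section{Relationship to the $L_p$ Minkowski problem}\label{section: minkowski}
The $L_p$ Minkowski problem \cite{Lut, CW} asks for a convex body $K\subset\R^n$ containing the origin such that
\begin{equation}\label{eq: minkowski}
h_K^{1-p}\,dS_K=\varphi\,d\mathcal H^{n-1}\qquad\text{on }S^{n-1}.
\end{equation}
For $p<0$, solutions are not unique in general \cite{JLW}. For $\varphi$ close to a constant, uniqueness was proved by Chen, Feng and Liu \cite{CFL} when $n=3$ and $p=0$, and by B\"or\"oczky and Saroglou \cite{BS} when $0\leq p<1$. The main step in these works is an a priori bound for $K$. Proposition~\ref{prop: classification} supplies such a bound for negative $p$, down to the critical exponent.

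\begin{theorem}\label{thm: minkowski}
Let $n\geq2$, $-n<p<0$ and $0<\theta<1$. There is $\delta>0$ such that if $\|\varphi-1\|_{C^\theta}<\delta$, then exactly one convex body containing the origin satisfies \eqref{eq: minkowski}.
\end{theorem}
\begin{proof}
Take $\alpha=-n-p$, so that $a=-p$. If $K$ solves \eqref{eq: minkowski} with $\varphi>0$, then $\{h_K=0\}$ is a null set. By \eqref{eq: sector} and homogeneity, the function $u=h_K^\beta/\beta$ satisfies
\[\det D^2u=\frac an\,\varphi\Big(\frac x{|x|}\Big)|x|^\alpha.\]

Let $K_j$ be solutions with data $\varphi_j\to1$ in $C^\theta$, and let $u_j$ be the corresponding functions. By John's lemma, we can choose $A_j\in GL(n)$ so that a subsequence of $A_j^TK_j$ converges to a convex body $K'\ni0$. Then $u_j\circ A_j\to h_{K'}^\beta/\beta$ locally uniformly, and so $\frac an(\det A_j)^2|A_jx|^\alpha dx$ converges to the Monge-Amp\`ere measure of the limit. As in the proof of Proposition~\ref{prop: blow-up}, Proposition~\ref{prop: classification} shows that a subsequence of $A_j$ converges to an invertible matrix, and that $K_j$ converges to a centered ball. Its radius is $1$ by \eqref{eq: minkowski}. Hence $h_{K_j}\to1$ uniformly along the full sequence.

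We finish as in \cite{CFL, BS}. The densities of $S_{K_j}$ are bounded in $C^\theta$ and bounded away from zero. By Caffarelli's estimates \cite{Caf2}, the functions $h_{K_j}$ are bounded in $C^{2,\theta}$, so they converge to $1$ in $C^{2,\theta/2}$. The linearization of $h\mapsto h^{1-p}\det(\nabla^2h+hI)$ at $h=1$ is $\Delta+n-p$. It is invertible, because $n-p$ lies strictly between the consecutive eigenvalues $n-1$ and $2n$ of $-\Delta$. By the inverse function theorem, for $\varphi$ close to $1$ there is exactly one solution in a fixed $C^{2,\theta/2}$ neighborhood of $1$. We have just shown that every solution lies in this neighborhood when $\delta$ is small.
\end{proof}

\begin{remark}
The theorem fails for $p=-n$, where every centered ellipsoid of volume $\omega_n$ solves \eqref{eq: minkowski} with $\varphi=1$. This corresponds to the failure of Theorem~\ref{thm: radial} at $\alpha=0$.
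\end{remark}

\end{document}
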